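# Invariant subbundles and algebraic hulls of arbitrary flat bundles over affine invariant submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila, Eskin and Möller proved that the maximal isometric $SL(2,\mathbb R)$-invariant subbundle of the Hodge bundle is flat. Filip and Eskin–Filip–Wright later determined all invariant subbundles of the Hodge bundle and its tensor powers, using Hodge theory. We determine the measurable invariant subbundles and the algebraic hull of *every* flat vector bundle over an affine invariant submanifold, with coefficients in any local field. No Hodge structure, semisimplicity or integrability is assumed.

## 1. Introduction

### 1.1 Setting

Let $\mathcal N$ be an affine invariant submanifold of a stratum, with all areas allowed, regarded as a connected immersed orbifold. Let $X$ be its universal cover. Let $\Gamma$ be its orbifold fundamental group, or any finite-index subgroup of it.

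Put $T=T_{\mathbb R}(\mathcal N)$. Period coordinates give a local diffeomorphism
$$D=(a,b):X\to T\times T,\qquad a=[\operatorname{Re}\omega],\quad b=[\operatorname{Im}\omega],$$
equivariant for the monodromy $\sigma:\Gamma\to GL(T)$. Let $p$ be the projection to absolute cohomology and $\langle\, ,\rangle$ the pulled-back intersection form, so that the area is $\langle a,b\rangle$. Write $\dim pT=2r$.

Let $X_1\subset X$ be the area-one locus and $\nu$ the affine probability measure on $M=\Gamma\backslash X_1$. The universal cover $\mathbf G$ of $GL^+(2,\mathbb R)$ acts on $X$, commutes with $\Gamma$, and acts linearly on $(a,b)$. Its subgroup $\widetilde{SL}(2,\mathbb R)$ preserves $\nu$.

Let $k$ be $\mathbb R$ or a non-archimedean local field; complex representations are treated as real ones. Let
$$\rho:\Gamma\to GL(V)$$
be **any** finite-dimensional representation over $k$.

A *subbundle* is a measurable $\Gamma$-equivariant map $E:X\to \operatorname{Gr}(V)$, up to null sets. It is *invariant* if $E\circ g=E$ almost everywhere for each $g\in\mathbf G$. It is *flat* if it is almost everywhere constant. Invariant subbundles are the usual measurable $SL(2,\mathbb R)$-invariant subbundles over $M$, extended by scaling.

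The *algebraic hull* [Zi] is the smallest algebraic subgroup $H'\subset GL(V)$, up to conjugacy, that admits a measurable $\Gamma$-equivariant $\mathbf G$-invariant map $X\to GL(V)/H'$.

### 1.2 The best previous results

* Avila–Eskin–Möller [AEM] proved that for $V=H^1$ the maximal isometric invariant subbundle, the Forni subbundle, is flat and orthogonal to $pT$.
* Filip [Fi1] proved that all invariant subbundles of $H^1$ and its tensor powers have invariant complements and depend polynomially on area-normalized period coordinates.
* Eskin–Filip–Wright [EFW] proved that the algebraic hull of absolute or relative cohomology is the stabilizer of the tautological plane in the Zariski closure of the monodromy.

The last theorem is the strongest extension of [AEM] that I know. These proofs rely on a variation of Hodge structure and on the Oseledets theorem. Neither is available for a general $\rho$, and I know of no earlier result for general $\rho$. My account of the literature is from memory.

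### 1.3 New results

**Theorem A.** *Let $\rho$ be arbitrary and let $E$ be an invariant subbundle.*

1. *If $k=\mathbb R$, then $E=R\circ D$ almost everywhere, for a single rational map $R:T\times T\dashrightarrow\operatorname{Gr}(V)$. This map is $GL(2,\mathbb R)$-invariant and $\Gamma$-equivariant.*
2. *If $k$ is non-archimedean, then $E$ is flat.*

For $k=\mathbb R$, let $G\subset GL(T)\times GL(V)$ be the Zariski closure of $(\sigma,\rho)(\Gamma)$. Let $\tau(x)=\operatorname{span}(a,b)$ be the tautological plane, and let $H_x\subset G$ be its stabilizer.

**Theorem B.** *Let $k=\mathbb R$ and $x_0\in X$.*

1. *Every invariant subbundle has a real-analytic representative. The map $E\mapsto E(x_0)$ is a bijection from invariant subbundles to $H_{x_0}$-invariant subspaces of $V$.*
2. *The algebraic hull is the Zariski closure of the image of $H_{x_0}$ in $GL(V)$.*

*For non-archimedean $k$, the algebraic hull is the Zariski closure of $\rho(\Gamma)$.*

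The next corollary is the general form of the main theorem of [AEM]. Call an invariant subbundle *isometric* if it carries a measurable, $\Gamma$-equivariant, $\mathbf G$-invariant inner product.

If $\rho$ is real and semisimple, the image of $G$ in $Sp(pT)\times GL(V)$ is reductive. Its Lie algebra then has a unique ideal $\mathfrak s$ mapping isomorphically onto $\mathfrak{sp}(pT)$, and $\mathfrak s$ acts on $V$.

**Corollary C.** *Let $k=\mathbb R$.*

1. *Suppose the Lie algebra of the Zariski closure of $\rho(\Gamma)$ has no quotient isomorphic to $\mathfrak{sp}(2r,\mathbb R)$. Then every invariant subbundle is flat, and the hull is the Zariski closure of $\rho(\Gamma)$.*
2. *For every $\rho$, the largest isometric invariant subbundle is*
$$F_V(x)=\{v\in V: H_xv\text{ is bounded}\}.$$
3. *Suppose $\rho$ is semisimple. Then every invariant subbundle has an invariant complement. The space $F_V(x)$ is annihilated by $\mathfrak{sp}(p\tau(x))\oplus\mathfrak{sp}(p\tau(x)^\perp)\subset\mathfrak s$. The bundle $F_V$ is flat if and only if $\mathfrak sF_V=0$. In that case it is orthogonal to $\mathfrak sV$ for every flat bilinear form.*

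For $V=H^1$, the nontrivial $\mathfrak s$-constituents are standard representations [Fi2]. Part 3 then says that $F_V$ is flat and symplectically orthogonal to $pT$, as in [AEM]. Flatness does fail for some $V$: if $r\ge2$, then $pa\wedge pb$ spans a non-flat isometric line in $\Lambda^2pT$.

**Corollary D.** *If the cocycles of two real representations $\rho_1,\rho_2$ are measurably cohomologous, then $\operatorname{tr}\rho_1=\operatorname{tr}\rho_2$. If both representations are semisimple, they are isomorphic.*

For bundles built from absolute or relative cohomology, the real cases of Theorems A and B are due to Filip and Eskin–Filip–Wright. What is new is the removal of every hypothesis on $\rho$.

For example, the results cover all linear representations of mapping class groups. They also cover all linear representations of the braid group $B_{2g+1}$, which is the fundamental group of a finite cover of $\mathcal H^{hyp}(2g-2)$. Among these are the Burau representations with parameter off the unit circle. Their local monodromy has an eigenvalue of modulus different from $1$, so they underlie no polarized variation of Hodge structure.

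### 1.4 Method and credit

Given an invariant line $L(a,b)$, let $\eta(b)$ be its span as $a$ varies. We show dynamically that $L(a,b)$ is the intersection of the spaces $\eta(b+ua)$. Thus each of $L$ and $\eta$ is recovered by averaging the other. One of the two averages is an X-ray transform, which gains half a derivative. Iteration gives smoothness, and a Wronskian argument then gives rationality.

Section 3 is a form of Hopf's argument. Section 4 replaces the use of Ledrappier's invariance principle in [EM] and [Fi1]. It uses a decomposition of measures on projective space in the style of Furstenberg. The Wronskian step is related to Timorin's work on smooth planarizations [Ti]. The passage from algebraic dependence on periods to the hull follows [EFW].

## 2. Conventions and quoted facts

Let $\Delta\subset P\subset\mathbf G$ be the connected diagonal and upper triangular subgroups. We use the lifts to $\mathbf G$ of
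$$g_t(a,b)=(e^ta,e^{-t}b),\qquad h_u(a,b)=(a,b+ua),\qquad w(a,b)=(-b,a).$$
They satisfy $wg_{-t}w^{-1}=g_t$ and $h_ug_t=g_th_{e^{2t}u}$.

Define $\pi:X\to X_1$ by $\pi(x)=\operatorname{diag}(1/\text{area}(x),1)\,x$. It preserves $b$ and commutes with $g_t$. A $\Delta$-invariant measurable map agrees almost everywhere with one that factors through $\pi$, and we always use such a version.

A *box* is an open subset of $X$ that $D$ maps diffeomorphically onto a product $A\times B$ of open balls. We identify it with $A\times B$.

We use two facts about strata.

**(F1) Hyperbolicity.** The norm $\sup_\gamma|\xi(\gamma)|/|a(\gamma)+ib(\gamma)|$, where $\gamma$ runs over saddle connections, is a continuous $\Gamma$-invariant Finsler metric [AGY, §2.2]. If $\xi=(s,0)$ is tangent to $X_1$ at $x$, the norm of $dg_{-t}\xi$ is
$$\sup_\gamma\frac{|s(\gamma)|}{|a(\gamma)+ie^{2t}b(\gamma)|},$$
which is nonincreasing in $t$. For almost every $x$, it tends to $0$ as $t\to\infty$ for all such $\xi$. Indeed, the Lyapunov exponents of $g_t$ on these vectors are at least $1-\lambda_2$, and $\lambda_2<1$ for every ergodic invariant probability measure [Fo, §2].

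**(F2) Monodromy of $T$** ([AEM], [Fi2], [EFW]). Put $K=T\cap\ker p$. The space $pT$ is symplectic. The Zariski closure $G_T$ of $\sigma(\Gamma)$ acts on $K$ through a finite group, and its identity component is
$$G_T^\circ=Sp(pT)\ltimes U,\qquad U=\operatorname{Hom}(pT,K).$$

Fact (F2) is not used in the proof of Theorem A.

We also use the standard theorems of Lusin, Lusin–Novikov and Chevalley, the Sobolev embedding theorem, and the fact that $H^s\cap L^\infty$ is an algebra for $s\ge0$ [Ta, Lemma A.8].

To prove Theorem A we may pass to a finite-index subgroup of $\Gamma$, because equivariance under the full group follows from the uniqueness of $R$. So in §§3–6 we assume, using a level structure, that $\Gamma$ acts freely. Fix a Borel fundamental domain $\mathcal F\subset X_1$.

## 3. A Hopf argument

Fix a box and choose $(a,a',b)$ uniformly in $A\times A\times B$. Put
$$x_t=g_{-t}\pi(a,b),\qquad x_t'=g_{-t}\pi(a',b).$$
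Let $\gamma_t\in\Gamma$ satisfy $\gamma_tx_t\in\mathcal F$, and put $y_t=\gamma_tx_t$ and $y'_t=\gamma_tx'_t$. Note that $b(y_t)=b(y'_t)$.

**Lemma 3.1.** *For any measurable map $\phi$ from $X_1$ to a separable metric space, $\operatorname{dist}(\phi(y_t),\phi(y'_t))\to0$ in probability as $t\to\infty$.*

*Proof.* The image under $\pi$ of the segment from $(a,b)$ to $(a',b)$ is a path in $X_1$ on which $b$ is constant. By Fubini, almost surely the decay in (F1) holds at almost every point of this path. Dominated convergence gives $\operatorname{dist}(y_t,y_t')\to0$ almost surely.

The images of $x_0$ and $x_0'$ in $M$ have absolutely continuous laws, and $\nu$ is $g_t$-invariant. So for each $\delta>0$ there is $\delta'>0$ with the following property, uniformly in $t$: each of $x_t,x_t'$ projects into any given set of measure less than $\delta'$ with probability less than $\delta$.

Choose a compact $C_0\subset\mathcal F$ of measure greater than $1-\delta'$, and a compact neighbourhood $C_1$ of $C_0$. By Lusin's theorem, $\phi$ is continuous on a compact $C\subset C_1$ with $C_1\setminus C$ of measure less than $\delta'$. For large $t$, both $y_t$ and $y'_t$ lie in $C$ with probability at least $1-4\delta$. Since $\phi|_C$ is uniformly continuous, the lemma follows. ∎

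**Lemma 3.2.** *Let $Z$ be a standard Borel $\Gamma$-space, and let $f:X\to Z$ be measurable, $\Gamma$-equivariant and $\Delta$-invariant.*

1. *Suppose that on every box there are Borel maps $f_i:B\to Z$, $i\in\mathbb N$, with $f(a,b)\in\{f_i(b):i\in\mathbb N\}$ almost everywhere. Then on every box $f$ is almost everywhere a function of $b$.*
2. *If $Z$ is countable, then $f$ is almost everywhere constant.*

*Proof.* (1) Cover $X_1$ by the $\pi$-images of countably many boxes. For $y\in X_1$, let $j$ index the first box whose image contains $y$. Let $i$ be the first index for that box with $f(y)=f_i(b(y))$. Put $\phi(y)=(j,i)$.

By Lemma 3.1, $\phi(y_t)=\phi(y'_t)$ with probability tending to one. Since $b(y_t)=b(y'_t)$, this equality implies $f(y_t)=f(y'_t)$, and hence $f(a,b)=f(a',b)$. The last event does not depend on $t$, so it has probability one.

(2) Apply (1) to $f$ and to $f\circ w$. Locally, $f$ is almost everywhere a function of $b$ alone, and also a function of $a$ alone. So it is locally almost everywhere constant, and $X$ is connected. ∎

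In particular $g_t$ is ergodic on $M$, and $\Delta$-invariant subbundles have constant rank.

## 4. Recovering an invariant line from its spans

Identify $V$ with $k^n$, with the maximum norm $|\cdot|$.

**Proposition 4.1.** *Let $L$ be an invariant line subbundle. On every box there is a measurable map $\eta:B\to\operatorname{Gr}_m(V)$, for some $m$, with the following properties.*

**(i)** *For almost every $b$, we have $L(a,b)\subset\eta(b)$ for almost every $a$, and each proper subspace of $\eta(b)$ contains $L(a,b)$ only for a null set of $a$.*

**(ii)** *For almost every $(a,b)$ and every $\varepsilon>0$ with $b+(-\varepsilon,\varepsilon)a\subset B$,*
$$L(a,b)=\{v: v\in\eta(b+ua)\text{ for almost every }|u|<\varepsilon\}.$$

*Proof.* **Step 1: construction of $\eta$.** Fix a box, a Borel version of $L$, and $b\in B$. Put $A_0=\emptyset$. For $j=1,\dots,n$, let $\mathcal S_j$ be the set of $j$-dimensional subspaces $S$ for which
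$$\{a\notin A_{j-1}:L(a,b)\subset S\}\tag{4.1}$$
has positive measure. Let $A_j$ be the union of $A_{j-1}$ and these sets.

By construction, a subspace of dimension less than $j$ contains $L(a,b)$ only for a null set of $a\notin A_{j-1}$. So the sets (4.1) are pairwise disjoint up to null sets, and $\mathcal S_j$ is countable. Also $A_n$ is conull.

For $a\in A_j\setminus A_{j-1}$, let $\eta(a,b)$ be a member of $\mathcal S_j$ containing $L(a,b)$. Applying the Lusin–Novikov theorem inductively, we can enumerate the families $\mathcal S_j$ by Borel functions of $b$ and take $\eta$ to be Borel.

For fixed $b$, the function $\eta(\cdot,b)$ has two properties:

* it takes countably many values and contains $L(\cdot,b)$ almost everywhere;
* for each subspace $S$ and almost every $a$, if $L(a,b)\subset S$ then $\eta(a,b)\subset S$.

These properties determine it almost everywhere on any open subset of $A$. Indeed, given two such functions, apply the second property of each to the values of the other.

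The groups $\Gamma$ and $\Delta$ preserve the foliation $b=\text{const}$ and its leafwise measure class. By uniqueness, the local definitions therefore patch to a $\Delta$-invariant subbundle $\eta\supset L$ on $X$. It has constant rank $m$. By Lemma 3.2(1) it depends only on $b$ in every box. The second property now gives (i).

The upper unipotent group preserves $b$. Covering its orbit segments by finitely many boxes, we see that it preserves $\eta$. So $\eta$ is $P$-invariant.

**Step 2: contraction.** For $x\in X_1$ put $\|v\|_x=|\rho(\gamma)v|$, where $\gamma x\in\mathcal F$. This is a measurable equivariant family of norms. Write $\operatorname{dist}_x$ for the associated distance.

Suppose $g\in\widetilde{SL}(2,\mathbb R)$ preserves a subbundle $W\supset L$. For $0\ne e\in L(x)$ define
$$J_W(g,x)=\frac{\|e\|_x}{\|e\|_{gx}}\ \sup_{0\neq v\in W(x)}\frac{\operatorname{dist}_{gx}(v,L(x))}{\|v\|_x}.$$
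This is the operator norm of parallel transport on $\operatorname{Hom}(L,W/L)$. It descends to $M$ and is submultiplicative. We claim that
$$J_\eta(g_{-t},\cdot)\to0\quad\text{in $\nu$-measure as }t\to\infty.\tag{4.2}$$

In a box choose $b,a_0,\dots,a_n$ independently and uniformly. Put $x^i=\pi(a_i,b)$, and choose $e_i\in L(x^i)$ measurably with $|e_i|=1$. By (i), the vectors $e_1,\dots,e_n$ almost surely span $\eta(b)$. Put
$$q_t=\|\cdot\|_{g_{-t}x^1},\qquad N_t=\sup_{0\ne v\in\eta(b)}q_t(v)/|v|.$$

Apply Lemma 3.1 to $\phi=(1_{\mathcal F},L)$. With probability tending to one, all the points $g_{-t}x^i$ lie in the same translate of $\mathcal F$, and so carry the same norm $q_t$. Moreover,
$$\operatorname{dist}_{q_t}(e_i,L(x^0))\le\epsilon_t\,q_t(e_i)\qquad(1\le i\le n),$$
where $\epsilon_t\to0$ in probability. Expand $v\in\eta(b)$ in a basis chosen among the $e_i$. With probability tending to one, we obtain
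$$J_\eta(g_{-t},x^0)\le C\,\epsilon_t\,\frac{N_t}{q_t(e_0)},\tag{4.3}$$
where $C$ is an almost surely finite random variable that does not depend on $t$.

It remains to show that $N_t/q_t(e_0)$ is bounded in probability. Put
$$\theta(b,\delta)=\sup_{0\ne\lambda\in\eta(b)^*}\ \operatorname{Prob}_{a_0}\big(|\lambda(e_0)|<\delta\|\lambda\|\big).$$
For almost every $b$, we have $\theta(b,\delta)\to0$ as $\delta\to0$. Otherwise, compactness of the unit sphere of $\eta(b)^*$ would give a nonzero functional vanishing on $e_0$ with positive probability, contrary to (i).

The norm $q_t$ is the maximum of the absolute values of $n$ linear functionals that do not depend on $a_0$. The restriction $\lambda$ of one of them to $\eta(b)$ has norm $N_t$, and $q_t(e_0)\ge|\lambda(e_0)|$. Hence
$$\operatorname{Prob}\big(q_t(e_0)<\delta N_t\big)\le\mathbb E\,\theta(b,\delta).$$
The right side does not depend on $t$ and tends to $0$ with $\delta$. Together with (4.3), this proves (4.2) on the image of each box, and hence on $M$.

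**Step 3: an invariant subbundle $W$ with $L\subset W\subset\eta$ equals $L$.** By (4.2), $J_W(g_{-t},\cdot)\to0$ in measure. Since $g_t=wg_{-t}w^{-1}$,
$$J_W(g_t,x)\le J_W(w,g_{-t}w^{-1}x)\;J_W(g_{-t},w^{-1}x)\;J_W(w^{-1},x).$$
The outer factors are finite, and their distributions do not depend on $t$. So $J_W(g_t,\cdot)\to0$ in measure as well. But if $W\ne L$, then
$$1\le J_W(g_t,g_{-t}x)\,J_W(g_{-t},x),$$
which is a contradiction.

**Step 4: proof of (ii).** For $0<\varepsilon\le\infty$ put
$$W_\varepsilon(x)=\{v:v\in\eta(h_ux)\text{ for almost every }|u|<\varepsilon\}.$$
These are scale-invariant subbundles containing $L$, and they decrease as $\varepsilon$ increases. Since $W_\varepsilon(g_tx)=W_{e^{2t}\varepsilon}(x)$, the integral $\int\dim W_\varepsilon\,d\nu$ is the same for all finite $\varepsilon$. So almost everywhere all the $W_\varepsilon$ equal $W:=W_\infty$.

The set $O_0=P\cdot\{h_u:u\in\mathbb R\}$ is an open neighbourhood of the identity in $\mathbf G$. For an open neighbourhood $O\subset O_0$ of the identity, put
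$$W_O(x)=\{v:v\in\eta(gx)\text{ for almost every }g\in O\}.$$
By the $P$-invariance of $\eta$ and Fubini, $W_\infty\subset W_O\subset W_\varepsilon$ for some $\varepsilon>0$. Thus $W_O=W$ almost everywhere.

For $g\in O_0$, take $O=O_0\cap O_0g^{-1}$. Then almost everywhere
$$W(gx)=W_O(gx)\supset W_{O_0}(x)=W(x).$$
So $W$ is invariant under $O_0\cap O_0^{-1}$, which generates $\mathbf G$.

Finally, for almost every $g\in O_0$ we have $W(gx)=W(x)\subset\eta(gx)$ for almost every $x$. Hence $W\subset\eta$. Step 3 gives $W=L$, which is (ii). ∎

## 5. Local regularity

This section uses no dynamics. Identify $T$ with $\mathbb R^d$.

**Proposition 5.1.** *Let $L$ and $\eta$ be measurable maps satisfying (i) and (ii). There is a nonempty open subset of $A\times B$ on which the following holds almost everywhere.*

* *If $k=\mathbb R$, then $L$ is spanned by a nowhere vanishing vector whose entries are polynomials in $a$ of degree at most $n^2$, with coefficients continuous in $b$.*
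* *If $k$ is non-archimedean, then $L$ is constant.*

### 5.1 Two averaging operators

Write $\mathcal A^s=H^s_{loc}\cap L^\infty_{loc}$, which is an algebra for $s\ge0$.

Given $(a_0,b_0)\in A\times B$, choose a neighbourhood $\Omega$ of it and $\varepsilon>0$ such that $b+ua$ stays in a compact subset of $B$ for $(a,b)\in\Omega$ and $|u|\le\varepsilon$. Let $\chi\ge0$ be smooth and positive exactly on $(-\varepsilon,\varepsilon)$. Let $0\le\psi\in C_c^\infty(A)$ be nonzero. Define
$$I_1f(a,b)=\int\chi(u)f(b+ua)\,du,\qquad I_2F(b)=\int\psi(a)F(a,b)\,da.$$

**Lemma 5.2.** *For $s\ge0$, the operator $I_1$ maps $\mathcal A^s(B)$ to $\mathcal A^{s+1/2}(\Omega)$, and $I_2$ maps $\mathcal A^s(A\times B)$ to $\mathcal A^s(B)$.*

*Proof.* Local boundedness is clear. For $I_2$, cut off, take the Fourier transform in $b$, and apply Cauchy–Schwarz in $a$.

The statement for $I_1$ is the classical smoothing property of the X-ray transform. We may assume $f\in H^s(\mathbb R^d)$. Let $\zeta\in C_c^\infty(\mathbb R^d)$. The Fourier transform in $b$ of $\zeta(a)I_1f(a,b)$ is $m_\xi(a)\hat f(\xi)$, where
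$$m_\xi(a)=\zeta(a)\hat\chi(-a\cdot\xi).$$

Put $[\xi]=1+|\xi|$. For a Schwartz function $\vartheta$ on $\mathbb R$, the integral of $|\vartheta(a\cdot\xi)|^2$ over $a$ in a fixed ball is $O([\xi]^{-1})$. Each $a$-derivative of $m_\xi$ costs at most a factor $[\xi]$. Therefore
$$\|m_\xi\|_{H^j}^2\le C_j[\xi]^{2j-1}$$
for integers $j\ge0$, and by Hölder's inequality for all real $j\ge0$. With $j=s+\frac12$,
$$\|\zeta I_1f\|_{H^j}^2\le C\int\Big([\xi]^{2j}\|m_\xi\|_{L^2}^2+\|m_\xi\|_{H^j}^2\Big)|\hat f(\xi)|^2d\xi\le C'\|f\|_{H^s}^2.\qquad∎$$

### 5.2 The real case of Proposition 5.1

**Smoothness.** Say that a measurable field $E$ of subspaces of $\mathbb R^n$, of constant dimension, is *of class $s$* if $E=\ker Q$ almost everywhere for some positive semidefinite matrix function $Q$ with entries in $\mathcal A^s$. This is a local property, by partitions of unity. Every such field is of class $0$.

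*If $E$ is of class $s$, so is $E^\perp$.* To see this, let $l$ be the rank of $Q$ almost everywhere, and let $\mu_1,\dots,\mu_l$ be its nonzero eigenvalues. The matrix
$$Q^\#=\prod_{i=1}^l(\mu_iI-Q)=\sum_{j=0}^l(-1)^j\operatorname{tr}(\Lambda^{l-j}Q)\,Q^j$$
equals $\mu_1\cdots\mu_l$ times the orthogonal projection onto $E$. So it is positive semidefinite with kernel $E^\perp$. Its entries are polynomials in those of $Q$, so they lie in $\mathcal A^s$. No lower bound on the $\mu_i$ is needed.

Now suppose $\eta=\ker Q$ is of class $s$. The kernel of an average of positive semidefinite matrices is the essential intersection of their kernels. So (ii) gives $\ker I_1Q=L$ almost everywhere on $\Omega$. Since $(a_0,b_0)$ was arbitrary, $L$ is of class $s+\frac12$ on $A\times B$.

Hence $L^\perp=\ker Q'$ for a positive semidefinite $Q'$ with entries in $\mathcal A^{s+1/2}$. By (i), $\ker I_2Q'=\eta^\perp$. So $\eta^\perp$, and therefore $\eta$, is of class $s+\frac12$.

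By induction and Sobolev embedding, $\eta=\ker Q$ almost everywhere for some $Q\in C^{n+1}(B)$.

**Polynomial dependence on $a$.** For $0\le i,j\le n$ put
$$Q_i(a,b)=\frac{d^i}{du^i}\Big|_{u=0}Q(b+ua),\qquad K_j=\bigcap_{i\le j}\ker Q_i.$$
By (ii) and continuity, for almost every $(a,b)$ the matrix $Q(b+ua)$ annihilates $L(a,b)$ for all small $u$. Thus $L\subset K_n$ almost everywhere.

By semicontinuity, there is a nonempty open set $\Omega'$ on which every $\dim K_j$ is constant. These $n+1$ dimensions lie between $1$ and $n$. So $K_j=K_{j+1}$ on $\Omega'$ for some $j<n$.

Fix $(a,b)\in\Omega'$ and put $q(u)=Q(b+ua)$. For small $u$, the spaces $K_j(a,b+ua)$ form a $C^1$ bundle. A $C^1$ section $v(u)$ satisfies $q^{(i)}v=0$ for $i\le j+1$. Differentiating gives $q^{(i)}v'=0$ for $i\le j$. So $v'$ is again a section, and the bundle is constant in $u$.

It follows that $K_j(a,b)\subset\ker Q(b+ua)$ for all small $u$. By (ii), $K_j\subset L$ almost everywhere on $\Omega'$. Therefore $L=K_n$ almost everywhere on $\Omega'$.

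Finally, $K_n$ is the kernel of a matrix of rank $n-1$ whose entries are polynomials in $a$ of degree at most $n$, with coefficients continuous in $b$. Cramer's rule gives the required vector on a smaller open set. ∎

### 5.3 The non-archimedean case of Proposition 5.1

The Grassmannians are now compact and totally disconnected, with countably many clopen subsets. Say that a measurable map $E$ to a Grassmannian is *of class $s$* if there is a real function $\beta$, positive almost everywhere, such that $\beta\,1_C(E)\in\mathcal A^s$ for every clopen set $C$. Again this is a local property, and every $E$ is of class $0$.

Suppose $\eta$ is of class $s$, with weight $\beta$. The tuples in $\operatorname{Gr}_m(V)^n$ whose intersection has dimension at most one form an open set. Write it as a countable union of compact open sets $\mathcal O_j$. On $\Omega$ define
$$\beta_j(a,b)=\int 1_{\mathcal O_j}\big(\eta(b+u_1a),\dots,\eta(b+u_na)\big)\prod_{i=1}^n\chi(u_i)\,\beta(b+u_ia)\,du_i.\tag{5.1}$$

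By (ii), for almost every $(a,b)$, almost all the tuples in (5.1) have intersection containing $L(a,b)$. A set of tuples of positive measure has intersection exactly $L(a,b)$: as long as a partial intersection is larger than $L(a,b)$, the next subspace cuts it down with positive probability. So almost everywhere some $\beta_j$ is positive.

Let $\mathcal O_j'\subset\mathcal O_j$ be the compact set of tuples with nonzero intersection. Intersection is a continuous map $\mathcal O'_j\to\mathbb P(V)$. Given a clopen $C\subset\mathbb P(V)$, choose a clopen $C_j\subset\mathcal O_j$ that meets $\mathcal O_j'$ exactly in the preimage of $C$.

Replacing $\mathcal O_j$ by $C_j$ in (5.1) gives $\beta_j1_C(L)$. The set $C_j$ is a finite disjoint union of products of clopen sets. So $\beta_j1_C(L)$ is a finite sum of products of functions $I_1f$ with $f\in\mathcal A^s$, and it lies in $\mathcal A^{s+1/2}$.

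By a diagonal choice, there are $c_j>0$ such that $\sum_j c_j\beta_j1_C(L)$ converges in the Fréchet space $\mathcal A^{s+1/2}(\Omega)$ for each of the countably many $C$. The weight $\sum_j c_j\beta_j$ shows that $L$ is of class $s+\frac12$.

Now run the same argument with the tuples $(L(a_1,b),\dots,L(a_n,b))$, with spans in place of intersections, and with $I_2$ and (i) in place of $I_1$ and (ii). The open set consists of the tuples whose span has dimension at least $m$. The span is continuous on the relatively closed subset where this dimension equals $m$. We conclude that $\eta$ is of class $s+\frac12$.

By induction and Sobolev embedding, $L$ has a weight $\beta$ for which $\beta$ and all the functions $\beta1_C(L)$ have continuous versions. On a ball where $\beta>0$, each $1_C(L)$ then has a continuous $\{0,1\}$-valued version, and so is almost everywhere constant. Hence $L$ is almost everywhere constant on that ball. ∎

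## 6. Proof of Theorem A

We need a version of a classical lemma on separately rational functions (compare [BM, Ch. IX]).

**Lemma 6.1.** *Let $f$ be a continuous real function on a product of balls. Suppose each $f(\cdot,b)$ is rational of degree at most $N$, and each $f(a,\cdot)$ is rational. Then $f$ is rational on some nonempty open set.*

*Proof.* Let $\Phi(a,b)$ be the vector with entries $a^\alpha f(a,b)$ and $a^\alpha$, for $|\alpha|\le N$. For each $b$, the vectors $\Phi(\cdot,b)$ span a proper subspace. Choose $b_0$ maximizing its dimension, and a basis $\Phi(a_i,b_0)$ of that subspace. For $b$ near $b_0$, the vectors $\Phi(a_i,b)$ are still a basis of the corresponding span.

Cramer's rule gives a vector $c(b)$ orthogonal to this basis, which is rational in $b$, continuous, and nonzero at $b_0$. The relation $c(b)\cdot\Phi(a,b)=0$ reads $P_1f+P_2=0$, where $P_1$ and $P_2$ are polynomials in $a$ with coefficients rational in $b$. If $P_1(\cdot,b_0)$ vanished identically, so would $P_2(\cdot,b_0)$, contradicting $c(b_0)\ne0$. So $f=-P_2/P_1$ on a nonempty open set. ∎

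By the Plücker embedding, it suffices to prove Theorem A for an invariant line $L$. Call a map $T\times T\dashrightarrow\mathbb P(V)$ *admissible* if it is rational (for $k=\mathbb R$) or constant (for $k$ non-archimedean). Let $Y\subset X$ be the open set of points $x$ near which $L=R_x\circ D$ almost everywhere, for some admissible $R_x$.

*The set $Y$ is nonempty.* In the non-archimedean case this follows from Propositions 4.1 and 5.1.

In the real case, let $Y'$ be the set of points near which the conclusion of Proposition 5.1 holds. It is open, nonempty, and invariant under $\Gamma$ and $\Delta$. By ergodicity it is conull, so it meets $wY'$. Near a point of $Y'\cap wY'$, the line $L$ has a continuous version that is rational of bounded degree in $a$ and in $b$ separately. Apply Lemma 6.1 successively to its coordinates in an affine chart of $\mathbb P(V)$. This gives a point of $Y$.

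*The local formulas agree.* The set $Y$ is invariant under $\Gamma$ and $\mathbf G$, so it is conull. The map $R_x$ is unique and locally constant in $x\in Y$. Hence it takes countably many values.

Invariance of $L$ gives $R_x\circ g=R_x$ for $g$ near the identity, and so for all $g\in GL(2,\mathbb R)$ by Zariski density. Thus $x\mapsto R_x$ is $\mathbf G$-invariant. It is also $\Gamma$-equivariant for the action
$$\gamma\cdot R=\rho(\gamma)\circ R\circ\sigma(\gamma)^{-1}.$$
By Lemma 3.2(2), it is almost everywhere equal to a single map $R$, which is therefore fixed by $\Gamma$. ∎

## 7. Proofs of Theorem B and the corollaries

### Proof of Theorem B

Let $k=\mathbb R$. Let $\mathcal P$ be the set of planes in $T$ on which $\langle\,,\rangle$ is nonzero. The image of $G$ in $G_T$ contains $G_T^\circ$. By (F2) and Witt's theorem, $G$ acts transitively on $\mathcal P$.

Let $V'$ be any algebraic representation of $G$, and let $E=R\circ D$ be an invariant subbundle for $V'$. Equivariance of $R$ under a group element is a Zariski closed condition, so $R$ is $G$-equivariant.

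The domain of definition of $R$ is therefore invariant under $G\times GL(2,\mathbb R)$. This group is transitive on $\{\langle a,b\rangle\ne0\}$. So $R$ is defined on all of that set, and descends to an analytic $G$-equivariant map $\mathcal P\to\operatorname{Gr}(V')$. In particular, for the analytic representative,
$$E(x)\text{ is }H_x\text{-invariant for every }x.\tag{7.1}$$

Equivariant maps from $\mathcal P=G/H_{x_0}$ to $\operatorname{Gr}(V)$ correspond bijectively to $H_{x_0}$-invariant subspaces. Composing such a map with $\tau$ gives an invariant subbundle. This proves part 1.

Let $H_V$ be the Zariski closure of the image of $H_{x_0}$ in $GL(V)$. The map
$$X\xrightarrow{\ \tau\ }G/H_{x_0}\longrightarrow GL(V)/H_V$$
shows that the hull is contained in $H_V$.

Conversely, suppose there is an equivariant invariant map $X\to GL(V)/H'$. By Chevalley's theorem, $H'$ is the stabilizer of a line $\ell$ in an algebraic representation $V'$ of $GL(V)$. We obtain an invariant line subbundle with values in the orbit $GL(V)\ell$. By (7.1), a conjugate of $H_V$ lies in $H'$. This proves part 2.

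For non-archimedean $k$, the same line subbundle is constant by Theorem A. So a conjugate of $\rho(\Gamma)$ lies in $H'$, which proves the last assertion. ∎

### Proof of Corollary C

Let $\mathfrak g\subset\mathfrak g_T\oplus\mathfrak g_V$ be the Lie algebras of the three Zariski closures, and let $\mathfrak u$ be the Lie algebra of $U$. The algebra $\mathfrak g$ surjects onto both summands. So $\mathfrak n=\mathfrak g\cap\mathfrak g_T$ is an ideal of $\mathfrak g_T$, and $\mathfrak g_T/\mathfrak n$ is a quotient of $\mathfrak g_V$.

(1) The hypothesis rules out $\mathfrak n\subset\mathfrak u$. So $\mathfrak n$ surjects onto the simple algebra $\mathfrak{sp}(pT)$, and $\mathfrak n\supset[\mathfrak n,\mathfrak u]=\mathfrak u$. Hence $G\supset G_T^\circ\times\{1\}$. This subgroup is transitive on $\mathcal P$, so $H_x$ and $G$ have the same image in $GL(V)$. Now apply Theorem B.

(2) The group $H_{x_0}$ acts on $F_V(x_0)$ through a relatively compact group, so it preserves an inner product. Transporting this inner product by $G$ shows that $F_V$ is isometric.

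Conversely, let $E$ be isometric, with dual inner product $q(x)\in\operatorname{Sym}^2E(x)$. Apply (7.1) to the line spanned by $(q(x),1)$ in $\operatorname{Sym}^2V\oplus\mathbb R$. It shows that $H_x$ fixes $q(x)$ for almost every $x$. So $E\subset F_V$.

(3) Here $\mathfrak g_T/\mathfrak n$ is reductive, so the abelian ideal $\mathfrak u$ has central image in it. Since $\mathfrak u=[\mathfrak g_T,\mathfrak u]$, this image is zero. Thus $U\times\{1\}\subset G$.

Let $\bar G$ be the image of $G$ in $Sp(pT)\times GL(V)$. The group $U$ is transitive on the planes in $\mathcal P$ with a given projection to $pT$. So the image $\bar H_x$ of $H_x$ is the full stabilizer of $p\tau(x)$ in $\bar G$.

Up to finite index, $\bar H_x$ is an extension of $Sp(2,\mathbb R)\times Sp(2r-2,\mathbb R)$ by a normal algebraic subgroup of a reductive group. Hence it is reductive, and Theorem B gives invariant complements.

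The algebra $\mathfrak{sp}(p\tau(x))\oplus\mathfrak{sp}(p\tau(x)^\perp)$ is semisimple without compact factors, and it preserves an inner product on $F_V(x)$. So it annihilates $F_V(x)$.

If $F_V$ is flat, the simple algebra $\mathfrak s$ acts on it with nonzero kernel, and so acts by zero. Conversely, the connected group with Lie algebra $\mathfrak s$ is transitive on the symplectic planes in $pT$. So it carries $F_V(x)$ to every other fibre of $F_V$. If $\mathfrak sF_V=0$, all these fibres coincide.

Finally, a flat bilinear form $\mathcal B$ is $\mathfrak s$-invariant. If $\mathfrak sF_V=0$, then $\mathcal B(v,\xi v')=-\mathcal B(\xi v,v')=0$ for all $v\in F_V$, $\xi\in\mathfrak s$ and $v'\in V$. ∎

### Proof of Corollary D

Take $V=V_1\oplus V_2$. The graph of a measurable conjugacy is an invariant subbundle. By (7.1), $V_1\cong V_2$ as $H_x$-modules for some $x$. So the two characters agree on every conjugate of $H_x$, that is, on every element of $G$ that preserves a plane in $\mathcal P$.

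Each connected component of $G$ maps onto a coset of $G_T^\circ$. By (F2), it contains an element for which $2$ and $1/2$ are simple eigenvalues on $T$. All nearby elements have simple real eigenvalues $\lambda$ and $\lambda^{-1}$ close to these, and the corresponding eigenvectors span a plane in $\mathcal P$.

The two characters thus agree on a nonempty open subset of every component of $G$. By analyticity they agree on $G$, and hence on $\Gamma$. In characteristic zero, a semisimple representation is determined by its character. ∎

Semisimplicity is needed for the last assertion of Corollary D. If $r=1$ and $K\neq0$, the splitting $T=\tau(x)\oplus K$ identifies the cocycles of $T$ and $pT\oplus K$. By (F2), these two representations are not isomorphic.
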